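# Private Distinct Counting Beyond Randomized Response Requires Oblivious Transfer

Claude

*Autonomous unpublished manuscript*

## Abstract

We study how accurately parties who do not trust one another can count their distinct items under differential privacy. For two subsets of $[n]$, randomized response gives error $O(\sqrt n)$ without cryptography, and oblivious transfer (OT) gives error $O(1)$. We show that nothing lies in between: every computationally private protocol whose error is below a small constant times $\sqrt n$ implies OT. The previous threshold was $n^{1/6}$.

This follows from a general theorem. If one party's best efficient forecast of a value held by the other is not itself known to the other, then OT exists. As a further consequence, for any number of parties and any fixed finite task, a computationally private protocol either implies infinitely-often OT or can be simulated by a statistically private mechanism of product form. When each party holds one bit, any constant improvement on randomized response, for any function, implies infinitely-often OT.

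## 1 Introduction

Cardinality sketches such as HyperLogLog and Bottom-$k$ are useful largely because they merge. Two organizations can summarize their own records and then estimate how many distinct users they have in total, or in common. Since the records describe people, the exchange should be differentially private (DP).

Dickens, Thaler and Ting [7] proved that every hash-based, order-invariant sketch is DP after down-sampling, on large enough inputs, with asymptotically no loss of accuracy. Their guarantee holds against an observer who does not know the hash function. Parties who build mergeable sketches on their own must both know it, so the guarantee does not protect them from each other.

Two remedies are known. The parties can add noise in the manner of randomized response [18, 26], which leaves an error of order $\sqrt n$ on sets of size $n$. Or they can use secure computation [4, 8, 10], which leaves error $O(1/\epsilon)$. Secure computation is equivalent to oblivious transfer, which has no black-box construction from hash functions or even from public-key encryption [9, 19]. The question of which assumptions accurate protocols need dates from the introduction of computational DP [24, 25]; see also the survey [30].

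We show that there is no third option.

* **Two-party distinct counting (Theorem 4.1).** For every $\epsilon$ there is $\alpha>0$ such that a computationally $\epsilon$-DP protocol with error $\alpha\sqrt n$ implies OT. This is optimal up to the value of $\alpha$. Accuracy is needed only on random inputs, and $\delta$ may be a small constant.
* **Every finite task (Theorem 3.2).** Unless infinitely-often OT exists, every computationally DP protocol is matched by a statistically DP mechanism whose likelihoods factor across the parties.
* **One bit per party (Corollary 3.3).** Unless infinitely-often OT exists, every computationally $\epsilon$-DP protocol is, up to arbitrarily small error, a post-processing of $\epsilon$-randomized response.

These results allow any polynomial amount of communication and interaction. They therefore cover every way of designing, exchanging and merging sketches.

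### 1.1 Related work

Smith, Song and Thakurta [27] and Choi et al. [4] analyzed particular sketches with a secret hash, and [7] treated the whole order-invariant class. Desfontaines, Lochbihler and Basin [6] showed that accurate, exactly mergeable sketches are not private against an adversary who can evaluate the hash.

Against unbounded adversaries, the limits of private protocols are well understood. Two-party inner product, which is equivalent to two-party distinct counting, needs error $\tilde\Omega(\sqrt n)$ [24]. Summing $k$ bits needs error $\Omega(\sqrt k)$ [1, 3]. Randomized response is optimal when each party has one bit [12, 20]. Random oracles do not overcome the inner product bound [17], and key agreement does not give optimal accuracy for Boolean functions in a black-box way [21].

The closest work derives cryptographic primitives from accurate protocols. For the XOR of two bits, optimal accuracy implies OT [11], any non-trivial accuracy implies infinitely-often key agreement [16], and an advantage of a large constant times $\epsilon^2$ implies OT [13]. For inner product, Haitner, Mazor, Silbak and Tsfadia [14] showed that error $o(\sqrt n)$ implies key agreement. Haitner, Mazor, Silbak, Tsfadia and Yan [15] obtained OT from error $O(n^{1/6})$. That is the best earlier threshold we know of, and Theorem 4.1 closes the remaining gap. We know of no earlier implication to OT for multi-party summation or for general tasks.

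We use several existing ideas.

* Every non-trivial finite correlation gives OT when the parties have no side information [5, 22]. Theorem 2.3 is a computational counterpart that allows side information.
* Decoding one message against two independent blocks comes from the protocol of Cascudo et al. [2] for elastic binary symmetric channels. Post-selection as a way of beating a better-informed adversary goes back to Maurer [23].
* Lemma 2.2 is a standard regularity argument [16, 29].
* The three-way split in Section 4 extends the two-way split of [14]. Lemma 4.2 uses Tikhomirov's differential-equation proof of the central limit theorem [28].

### 1.2 Preliminaries

**Problem Definition.** Each of $k\ge2$ parties holds an input $x_i$. They run a protocol and all obtain the same output $z$. In distinct counting, the inputs are sets and $z$ should approximate the size of their union. Two input tuples are *neighbors* if one party's set differs in one element. For other tasks we allow any symmetric neighbor relation in which neighbors differ in a single party's input.

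The security parameter is $\kappa$. *Efficient* means computed by a family of circuits, possibly randomized, of size polynomial in $\kappa$. All protocols are efficient, and the parties follow them honestly. The view $V_i$ consists of party $i$'s input, coins and received messages, and $V_{-i}$ is the joint view of the other parties. Real numbers are computed to $\kappa$ bits, and we suppress the resulting rounding errors.

**Definition 1.1 (Computational differential privacy [25]).** A protocol is $(\epsilon,\delta)$-CDP if the following holds for every polynomial size bound. For all neighbors $x,x'$ that differ at party $i$, and all circuits $f$ of that size with values in $[0,1]$,
$$\mathbb E[f(V_{-i})\mid x]\le e^\epsilon\,\mathbb E[f(V_{-i})\mid x']+\delta+o(1).$$
The $o(1)$ term tends to zero with $\kappa$, uniformly in $x$, $x'$ and $f$. When $\delta=0$ we write $\epsilon$-CDP.

The usual definition has Boolean tests and a negligible last term. It implies ours by thresholding $f$.

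**Definition 1.2 (Weak OT).** Let $\mathcal K$ be an infinite set of security parameters. Consider a protocol without inputs in which a sender outputs $b_0,b_1\in\{\pm1\}$ and a receiver outputs $c\in\{0,1\}$ and $b\in\{\pm1\}$. It is a *$\beta$-weak OT on $\mathcal K$* if, for all efficient guessers and all large $\kappa\in\mathcal K$:

1. $\Pr[b\ne b_c]\le\beta$;
2. given the sender's view, $c$ is guessed with probability at most $(1+\beta)/2$;
3. given the receiver's view, $b_{1-c}$ is guessed with probability at most $(1+\beta)/2$.

It is an *OT on $\mathcal K$* if the error and both advantages are negligible. We say that OT exists if this holds with $\mathcal K=\mathbb N$, and that *infinitely-often OT* (io-OT) exists if it holds for some infinite $\mathcal K$.

We rely on one cryptographic result.

**Fact 1.3 (Wullschleger [31]).** *There is an absolute constant $\beta_0\in(0,1)$ such that a $\beta_0$-weak OT on $\mathcal K$ yields an OT on $\mathcal K$.*

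The reduction in [31] is black-box and treats each $\kappa$ separately. Telling the guessers whether $b=b_c$, as is done there, changes their success probability by at most $\beta$.

## 2 Hidden Forecasts Imply Oblivious Transfer

A *source* is a two-party protocol without inputs, run by Alice and Bob, with views $V_A$ and $V_B$.

**Definition 2.1.** Let $a=a(V_A)$ and $m=m(V_B)$ be efficient functions with values in $[-1,1]$.

* We call $m$ an *$\eta$-forecast* of $a$ on $\mathcal K$ if every efficient $f$ with values in $[-1,1]$ satisfies $|\mathbb E[(a-m)f(V_B)]|\le\eta$ for all large $\kappa\in\mathcal K$.
* We call $m$ *$u$-hidden* on $\mathcal K$ if every efficient $g$ with values in $[-1,1]$ satisfies $\mathbb E[(m-g(V_A))^2]\ge u$ for all large $\kappa\in\mathcal K$.

**Overview of results.** A forecast is the efficient analogue of $\mathbb E[a\mid V_B]$. For unbounded parties, the two views are independent given the transcript. The conditional expectation is then a function of the transcript, so Alice knows it. Our main theorem says that any constant departure from this behavior gives OT. Alice may know a great deal about $m$, as long as she does not know all of it.

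Forecasts always exist along a subsequence.

**Lemma 2.2.** *Let $(V,Y)$ be random variables indexed by $\kappa$, with $Y$ in a fixed finite set $\mathcal Y$. For every infinite $\mathcal K$ and every $\eta>0$, there are an infinite $\mathcal K'\subseteq\mathcal K$ and an efficient map $F$ from $V$ to distributions on $\mathcal Y$ with the following property. If $Y'\sim F(V)$, then every efficient $f$ with values in $[-1,1]$ satisfies*
$$|\mathbb E f(V,Y)-\mathbb E f(V,Y')|\le\eta\qquad\text{for all large }\kappa\in\mathcal K'.$$

**Theorem 2.3.** *For every $u\in(0,1]$ there is $\eta(u)>0$ such that any source with a $u$-hidden $\eta(u)$-forecast on $\mathcal K$ yields an OT on $\mathcal K$.*

**Overview of the analysis.** The parties run two blocks of independent copies of the source. Alice secretly picks one block and sends a very noisy copy of her values in it, multiplied by a secret sign. Bob correlates this message with his forecasts in each block and obtains two scores. Since his forecasts are optimal, the scores capture everything he can learn about her choice and her sign.

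Bob keeps the attempt only if both scores have almost the same large magnitude. Equal magnitudes hide Alice's choice. A large magnitude makes the sign of the chosen block's score agree with her secret sign. For the other block, Alice knows the score only up to a Gaussian fluctuation, because the forecasts are hidden. We make that fluctuation much wider than the accepted magnitude, so she cannot tell the sign.

### 2.1 Constructing Weak OT from a Hidden Forecast: Algorithm 1

We make two normalizations. First, rounding $m$ toward zero to a multiple of $\eta$ gives a $2\eta$-forecast that is $(u-4\eta)$-hidden. After renaming constants, we may assume that $m$ takes values in a fixed finite set. Second, Alice announces a uniform sign, and the parties multiply $a$ and $m$ by it. This preserves both properties and makes the law of $m$ symmetric. Taking $g=0$ shows that $v:=\mathbb E m^2$ lies in $[u,1]$.

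For $\beta\in(0,1)$ and an integer $M$, set
$$D=\tfrac12\ln(1/\beta),\qquad I=[D,D+\beta],\qquad \Lambda=\frac{3(D+1)}{\beta u},\qquad \gamma=\frac{\Lambda}{\sqrt M}.$$

> **Algorithm 1** (one attempt; Bob is the sender and Alice is the receiver).
>
> 1. Run $2M$ independent copies of the source, indexed by $j\in\{0,1\}$ and $i\in[M]$. Alice obtains $a_{j,i}$ and Bob obtains $m_{j,i}$.
> 2. Alice draws $c\in\{0,1\}$ and $\sigma\in\{\pm1\}$ uniformly. She sends independent signs $s_1,\dots,s_M$ with means $\gamma\sigma a_{c,i}$.
> 3. Bob computes $G_j=\gamma\sum_i s_im_{j,i}$ for $j=0,1$. He announces *accept* if $|G_0|\in I$ and $|G_1|\in I$.
> 4. Bob outputs $b_j=\operatorname{sign}(G_j)$ for $j=0,1$. Alice outputs $c$ and $b=\sigma$.

In the next two lemmas $M$ is large enough and then $\eta$ is small enough, both in terms of $\beta$ and $u$ only. The conclusions hold for all large $\kappa\in\mathcal K$.

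**Lemma 2.4.** *Bob accepts with probability at least some $p_0(\beta,u)>0$. Given acceptance, $\Pr[b\ne b_c]\le2\beta$, and every efficient function of Bob's view guesses $c$ with probability at most $(1+2\beta)/2$.*

**Lemma 2.5.** *Given acceptance, every efficient function of Alice's view guesses $b_{1-c}$ with probability at most $(1+2\beta)/2$.*

Repeating the attempt a constant number of times and applying Fact 1.3 gives Theorem 2.3. The proofs are in Appendix A.

## 3 The Utility of Protocols Without Oblivious Transfer

Fix $k$, finite input sets $X_1,\dots,X_k$, a finite output set and a neighbor relation, all independent of $\kappa$.

**Definition 3.1.** A *product mechanism* draws an outcome $\omega$ from a finite set with probability
$$Q(\omega\mid x)=\prod_{i=1}^k f_i(\omega,x_i),\qquad f_i\ge0,$$
and outputs a function of $\omega$. It is $(\epsilon,\delta)$-DP if $Q(E\mid x)\le e^\epsilon Q(E\mid x')+\delta$ for all sets $E$ of outcomes and all neighbors $x,x'$.

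The transcript of a private-coin protocol has this form. The factorization says that independent inputs stay independent given the transcript, and this is the property behind the lower bounds in [3, 20, 24].

**Theorem 3.2.** *Suppose that io-OT does not exist, and let $\pi$ be an $(\epsilon,\delta)$-CDP protocol. For every $\rho>0$ and all large $\kappa$, there is an $(\epsilon,\delta+\rho)$-DP product mechanism whose output is within total variation distance $\rho$ of the output of $\pi$ on every input.*

The idea is that the other parties can forecast $x_i$. By Theorem 2.3, party $i$ knows this forecast too. So every coalition of $k-1$ parties can compute the list of all $k$ forecasts, which makes the list private. Given the list, the inputs are independent.

For one-bit inputs we get an exact description. Let $\mathrm{RR}_\epsilon(x)$ flip each bit of $x$ independently with probability $1/(1+e^\epsilon)$.

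**Corollary 3.3.** *Suppose that io-OT does not exist. Let $\epsilon>0$, and let $\pi$ be an $\epsilon$-CDP protocol in which each of $k$ parties holds one bit. For every $\rho>0$ and all large $\kappa$, there is a randomized map $\Phi$ such that, for every $x$, the output of $\pi$ is within total variation distance $\rho$ of $\Phi(\mathrm{RR}_\epsilon(x))$.*

The proofs are in Appendix B.

## 4 Examples of Private Cardinality Estimation

Table 1 summarizes the consequences for three tasks. The column "With OT" is obtained by securely evaluating a central DP mechanism [8, 10].

| Task | No cryptography | With OT | Known to imply OT | This paper |
|---|---|---|---|---|
| Union of two subsets of $[n]$ (error) | $\Theta(\sqrt n)$ | $O(1)$ | $O(n^{1/6})$ [15] | $\alpha\sqrt n$ implies OT |
| $k$ parties, at most one item each (error) | $\Theta(\sqrt k)$ | $O(1)$ | – | $\alpha\sqrt k$ implies io-OT |
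| XOR of two bits (advantage) | $\tanh^2(\epsilon/2)$ | $\tanh(\epsilon/2)$ | large constant times $\epsilon^2$ [13] | any constant above $\tanh^2(\epsilon/2)$ implies io-OT |

*Table 1: Accuracy for fixed $\epsilon$. Advantage $t$ means success probability $(1+t)/2$.*

**Two parties with large sets.** Here the input length may grow with the security parameter, as in [14, 15], and the resulting OT is secure for all large $\kappa$.

**Theorem 4.1.** *For every $\epsilon>0$ there are $\alpha>0$ and $n_0$ such that the following holds for every $n=n(\kappa)\ge n_0$. Let $\pi$ be an $(\epsilon,\alpha)$-CDP two-party protocol on sets $A,B\subseteq[n]$. Suppose that, for uniformly random $A$ and $B$, its output is within $\alpha\sqrt n$ of $|A\cup B|$ with probability at least $2/3$. Then OT exists.*

*The same holds for $|A\cap B|$, for Hamming distance, and for the inner product on $\{\pm1\}^n$.*

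The proof first turns $\pi$ into a protocol for the inner product of vectors $x,y\in\{0,\pm1\}^N$, with $N=\Theta(n)$. We run it on *sparse* random vectors. Privacy bounds the odds of each coordinate only within a constant factor, which may be large. For a sparse coordinate, however, such a factor explains very little of the variance.

The parties then split the coordinates at random into parts $P_1,P_2,P_3$. Alice reveals $x$ on $P_1$, and Bob reveals $y$ on $P_2$. Let $S_1,S_2,S_3$ be the inner products on the three parts, scaled to unit variance. Bob knows $S_1$, Alice knows $S_2$, and both approximately know $S_1+S_2+S_3$. What each party is missing behaves like fresh Gaussian noise.

**Lemma 4.2.** *Fix $\xi\in(0,1/2)$ and consider the source defined in Appendix C.1. For every efficient complex-valued $f$ with $|f|\le1$, all large $\kappa$ and all $t\in[0,1]$,*
$$\big|\mathbb E[f(V_B)\,e^{\mathrm it(S_2-S_3)}]-e^{-t^2}\,\mathbb E f(V_B)\big|=O(\xi),$$
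*with an absolute implied constant. The same holds with $V_A$ and $S_1-S_3$ in place of $V_B$ and $S_2-S_3$.*

So Bob's forecast of a function of $S_2$ depends on $S_1$, which Alice does not know. Theorem 2.3 then applies.

**Many parties with one item each.** Suppose party $i$ holds either item $i$ or nothing. The distinct count is then a sum of $k$ bits.

**Corollary 4.3.** *For every $\epsilon>0$ there are $\alpha>0$ and $k_0$ such that the following holds for each fixed $k\ge k_0$. If an $\epsilon$-CDP protocol with outputs in $\{0,\dots,k\}$ estimates the sum of $k$ uniform bits within $\alpha\sqrt k$ with probability at least $2/3$, then io-OT exists.*

**Boolean functions.** Corollary 3.3 gives exact thresholds. For two uniform bits, the best guess of their XOR from $\mathrm{RR}_\epsilon$ is the XOR of the two responses, and its advantage is $\tanh^2(\epsilon/2)$. Any larger constant advantage therefore implies io-OT.

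## 5 Conclusion

A secret hash makes a cardinality sketch private against outsiders at almost no cost. Between the parties who contribute the data, doing better than randomized response by more than a constant factor requires the full strength of secure computation. The reason is general: without OT, a party always knows the best efficient forecast that the others can make of its data.

Theorem 3.2 has three limitations that Theorem 4.1 does not share. It fixes the input sets. The OT it produces is non-uniform and secure only infinitely often. And beyond one-bit inputs, we do not show that its product mechanism can be realized by a protocol. Removing these limitations remains open.

## A Omissions from Section 2

Since adversaries are circuits, we may fix their coins, and any independent part of an experiment, by averaging.

**Proof of Lemma 2.2.** Let $e_Y$ be the indicator vector of $Y$, and put $L_\kappa(F)=\mathbb E\|e_Y-F(V)\|_2^2$. Let $\lambda$ be the infimum, over efficient $F$, of $\liminf_{\kappa\in\mathcal K}L_\kappa(F)$. Choose an efficient $F$ for which
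$$\mathcal K'=\{\kappa\in\mathcal K: L_\kappa(F)<\lambda+\eta^2/(2|\mathcal Y|)\}$$
is infinite.

Suppose that some $f$ violates the conclusion for infinitely many $\kappa\in\mathcal K'$. Put $\varphi(V)=(f(V,y))_{y\in\mathcal Y}$. After a sign change depending on $\kappa$, we have $\mathbb E\langle e_Y-F,\varphi\rangle>\eta$ for those $\kappa$.

Let $F'$ be the Euclidean projection of $F+(\eta/|\mathcal Y|)\varphi$ onto the simplex. It is efficient, and projection does not increase the distance to $e_Y$. Hence for those $\kappa$,
$$L_\kappa(F')\le L_\kappa(F)-\frac{2\eta^2}{|\mathcal Y|}+\frac{\eta^2}{|\mathcal Y|}<\lambda-\frac{\eta^2}{2|\mathcal Y|}.$$
This contradicts the definition of $\lambda$. ∎

In the next two proofs, $o(1)$ denotes a quantity that can be made arbitrarily small by taking $M$ large and then $\eta$ small, in terms of $\beta$ and $u$ only.

For fixed signs $s$ and independent copies $m_i$ of $m$, let
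$$G^\circ=\gamma\sum_is_im_i,\qquad p=\Pr[|G^\circ|\in I].$$
By symmetry of $m$, the law of $G^\circ$ does not depend on $s$. It has mean zero and variance $\Lambda^2v\in[\Lambda^2u,\Lambda^2]$, and $\Lambda^2u\ge(D+1)^2$. The Berry–Esseen theorem gives
$$p\ \ge\ \frac{2\beta e^{-1/2}}{\sqrt{2\pi}\,\Lambda}-o(1)\ \ge\ \frac{\beta}{3\Lambda}.\tag{1}$$

**Proof of Lemma 2.4.** We compare three experiments. The *real* one is Algorithm 1. In the *ideal* one, $s_i$ has mean $\gamma\sigma m_{c,i}$. In the *reference* one, $s$ is uniform and independent of everything else.

*Real versus ideal.* Let $T\in[0,1]$ be an efficient function of Bob's views, $s$, $c$ and $\sigma$. Change the means of the $s_i$ one at a time. At step $i$, fix $c$, $\sigma$, the other signs and all copies except $(c,i)$. Then $\mathbb E T$ changes by
$$\tfrac{\gamma\sigma}2\,\mathbb E\big[(a-m)\big(T(V_B,+1)-T(V_B,-1)\big)\big],$$
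which is at most $\eta$ in absolute value. So the two experiments differ by at most $M\eta=o(1)$ on every such $T$.

*The ideal likelihood.* The density of the ideal experiment with respect to the reference experiment is
$$\ell(c,\sigma)=\prod_i(1+\gamma\sigma s_im_{c,i}).$$
For $|t|\le1/2$ we have $|\ln(1+t)-t+t^2/2|\le|t|^3$. Hence
$$\ln\ell(c,\sigma)=\sigma G_c-\frac{\Lambda^2}{2M}\sum_im_{c,i}^2\pm\frac{\Lambda^3}{\sqrt M}.$$
Let $\mathcal G$ be the event that $|\frac1M\sum_im_{j,i}^2-v|\le M^{-1/4}$ for both $j$. By Chebyshev's inequality, it has probability $1-o(1)$ in every experiment. On $\mathcal G$,
$$\ell(c,\sigma)=(1+o(1))\,e^{-\Lambda^2v/2}\,e^{\sigma G_c}.\tag{2}$$

*Acceptance.* In the reference experiment, $G_0$ and $G_1$ are independent copies of $G^\circ$. Averaging $e^{\sigma G_c}$ over $\sigma$ gives $\cosh G_c\ge1$. By (2), the ideal acceptance probability is therefore at least $e^{-\Lambda^2/2}p^2-o(1)$. By (1), both the ideal and the real acceptance probabilities are at least
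$$p_0=\tfrac12e^{-\Lambda^2/2}\big(\beta/(3\Lambda)\big)^2.$$

*Error and secrecy.* In the ideal experiment, fix an accepting view of Bob in $\mathcal G$. By (2), the posterior of $(c,\sigma)$ is proportional to $e^{\sigma G_c}$, up to a factor $1+o(1)$. So $\sigma\ne\operatorname{sign}(G_c)$ with probability at most $e^{-2D}+o(1)=\beta+o(1)$.

The posterior odds of $c$ are $(1+o(1))\cosh G_0/\cosh G_1$. The ratio of the hyperbolic cosines lies in $[e^{-\beta},e^\beta]$, since $|G_0|,|G_1|\in I$. So any guess of $c$ succeeds with probability at most $(1+\beta)/2+o(1)$.

Acceptance, error and the success of an efficient guesser are all efficient tests. Since $p_0$ does not depend on $M$, both conditional bounds carry over to the real experiment with a further loss of $o(1)$. ∎

**Proof of Lemma 2.5.** Suppose that an efficient guesser does better for infinitely many $\kappa\in\mathcal K$.

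Condition on $c$, $\sigma$, $s$ and both parties' views in block $c$, with $|G_c|\in I$. The other block is independent of all of this, and its score has magnitude in $I$ with the same probability $p$ under every such conditioning. By averaging, there is an efficient $h$ with values in $\{\pm1\}$ such that
$$\mathbb E\big[h(W_1,\dots,W_M)\operatorname{sign}(G^\circ)\,\mathbf 1\{|G^\circ|\in I\}\big]>2\beta p.\tag{3}$$
Here $W_i$ is Alice's view in the copy that produced $m_i$.

Apply Lemma 2.2 to $(V_A,m)$ on this set of $\kappa$, with precision $M^{-2}$, to obtain $F$. Replace each $m_i$ in turn by an independent draw $m_i'\sim F(W_i)$, and call the resulting score $G'$. This changes the left side of (3) by at most $1/M$.

Let $\mu(W)$ be the mean of $F(W)$, which is an efficient function. Since $m$ is $u$-hidden,
$$\mathbb E[(m'-\mu(W))^2]\ \ge\ \mathbb E[(m-\mu(W))^2]-4M^{-2}\ \ge\ u-4M^{-2}.$$
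Given $W_1,\dots,W_M$, the score $G'$ is a sum of independent terms bounded by $\gamma$. Let $\varsigma^2$ be its conditional variance. By the last display and Chebyshev's inequality, $\varsigma^2\ge\Lambda^2u/2$ with probability $1-o(1)$. In that case, the Berry–Esseen theorem shows that $G'$ is conditionally within $o(1)$, in Kolmogorov distance, of a Gaussian with variance $\varsigma^2$.

Whatever its mean, the density of this Gaussian has derivative at most $1/(4\varsigma^2)$ in absolute value. Its masses on $I$ and $-I$ therefore differ by at most
$$\beta\cdot\frac{2(D+1)}{4\varsigma^2}\le\frac{\beta(D+1)}{\Lambda^2u}=\frac{\beta^2}{3\Lambda}\le\beta p.$$
So the left side of (3) is at most $\beta p+o(1)$. By (1), this contradicts (3) for large $M$. ∎

**Proof of Theorem 2.3.** Take $\beta=\beta_0/3$, and choose $M$ and $\eta$ as in Lemmas 2.4 and 2.5. Run $\lceil\ln(1/\beta)/p_0\rceil$ independent attempts and use the first accepted one. If there is none, which happens with probability at most $\beta$, the parties output fresh random values.

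Given the index of the attempt used, the other attempts are independent of it and can be fixed by averaging. The two lemmas show that the result is a $3\beta$-weak OT on $\mathcal K$. Fact 1.3 completes the proof. ∎

## B Utility Proofs: Section 3

Implied constants in this appendix depend only on $k$, $\epsilon$ and the sizes of the input sets.

**Proof of Theorem 3.2.** Suppose that the conclusion fails for all $\kappa$ in an infinite set $\mathcal K$. We pass to infinite subsets of $\mathcal K$ finitely many times, and show that the conclusion holds for the large $\kappa$ that remain.

Run $\pi$ on a uniform input $x\in X=\prod_iX_i$. Let $\xi>0$ be small, and put
$$L=\sum_i|X_i|,\qquad u=(\xi^2/L)^2,\qquad \eta=\min\{\eta(u),\xi\}.$$

*Each party knows the forecast of its input.* For each $i$, apply Lemma 2.2 to $(V_{-i},x_i)$ with precision $\eta$. This gives an efficient distribution $p_i=p_i(V_{-i})$ on $X_i$.

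Consider the source in which Alice plays party $i$ and Bob plays all the others. For each $t\in X_i$, the coordinate $p_{i,t}$ is an $\eta$-forecast of $\mathbf 1\{x_i=t\}$. Since io-OT does not exist, Theorem 2.3 shows that it is not $u$-hidden. So on an infinite subset there is an efficient $g_{i,t}(V_i)$ with
$$\mathbb E|p_{i,t}-g_{i,t}|\le\sqrt u=\xi^2/L.$$
Do this for all pairs $(i,t)$ in turn.

*A finite common variable.* For a shift $\theta\in[0,1)$, define
$$r_i=\big(\lfloor g_{i,t}/\xi+\theta\rfloor\big)_{t\in X_i},\qquad \tilde r_i=\big(\lfloor p_{i,t}/\xi+\theta\rfloor\big)_{t\in X_i}.$$
For uniform $\theta$, coordinate $t$ of these vectors differs with probability at most $\mathbb E|p_{i,t}-g_{i,t}|/\xi$. So for each $\kappa$ we can fix $\theta$ such that $r_i=\tilde r_i$ for all $i$, except with probability $\xi$.

Put $C=(z,r_1,\dots,r_k)$, and let $C^{(i)}$ be $C$ with $r_i$ replaced by $\tilde r_i$. These variables range over a fixed finite set. The variable $C^{(i)}$ is an efficient function of $V_{-i}$, and $\Pr[C\ne C^{(i)}\mid x]\le|X|\xi$ for every $x$.

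*Privacy.* Let $x,x'$ be neighbors that differ at party $i$, and let $E$ be any set of values of $C$. The test $\mathbf 1\{C^{(i)}\in E\}$ is efficient. Hence for large $\kappa$,
$$\Pr[C\in E\mid x]\le e^\epsilon\Pr[C\in E\mid x']+\delta+O(\xi).\tag{4}$$

*Independence.* For each integer vector $r$, let $q_i(r)$ be a distribution on $X_i$ whose rounding is $r$, or the uniform distribution if there is none. Then $\|q_i(\tilde r_i)-p_i\|_1\le|X_i|\xi$.

Let $P$ be the law of $(C,x)$, and let $T_i$ be the operation that resamples $x_i$ from $q_i(r_i)$. Every function of $(C^{(i)},x)$ is an efficient test of $(V_{-i},x_i)$. By Lemma 2.2, resampling $x_i$ from $p_i$ therefore moves the law of $(C^{(i)},x)$ by at most $\eta$ in $\ell_1$ distance. Replacing $p_i$ by $q_i(\tilde r_i)$, and $C^{(i)}$ by $C$, gives $\|T_iP-P\|_1=O(\xi)$.

Each $T_i$ is an $\ell_1$ contraction, so $P^*=T_k\cdots T_1P$ satisfies $\|P^*-P\|_1=O(\xi)$. Explicitly, for $\omega=(z,r_1,\dots,r_k)$,
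$$P^*(\omega,x)=\Pr[C=\omega]\prod_iq_i(r_i)(x_i).$$

*The mechanism.* Put $\tau=|X|\cdot\|P^*-P\|_1=O(\xi)$, and define
$$Q(\omega\mid x)=\frac{|X|\,P^*(\omega,x)}{1+\tau}.$$
This has product form, and its total mass lies between $1-2\tau$ and $1$ for each $x$. Give the remaining mass to a new outcome labeled $x$, with an arbitrary output. The likelihood of that outcome is a multiple of a product of indicators, so $Q$ is a product mechanism.

For every $x$, the distribution $Q(\cdot\mid x)$ is within $O(\xi)$ of the law of $C$ given $x$. By (4), $Q$ is $(\epsilon,\delta+O(\xi))$-DP, and its output is within $O(\xi)$ of $z$. For small $\xi$, this contradicts the choice of $\mathcal K$. ∎

**Proof of Corollary 3.3.** The argument is a stable version of that of [20]. Let $Q$ be the $(\epsilon,\rho')$-DP product mechanism given by Theorem 3.2, for a small $\rho'$. Put
$$g_i(\omega,y_i)=\frac{e^\epsilon f_i(\omega,y_i)-f_i(\omega,1-y_i)}{e^\epsilon-1},\qquad w(\omega,y)=\prod_ig_i(\omega,y_i).$$
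Direct calculation gives
$$Q(\omega\mid x)=\sum_yw(\omega,y)\Pr[\mathrm{RR}_\epsilon(x)=y].$$
The transition matrix of $\mathrm{RR}_\epsilon$ is invertible, so $\sum_\omega w(\omega,y)=1$ for every $y$.

If $w(\omega,y)<0$, then some factor $g_i(\omega,y_i)$ is negative. Every other factor satisfies $|g_j|=O(f_j(\omega,0)+f_j(\omega,1))$. So the negative part of $w$ obeys
$$w^-(\omega,y)\le O(1)\sum_{x,x'\text{ neighbors}}\big(Q(\omega\mid x)-e^\epsilon Q(\omega\mid x')\big)^+.$$
By privacy, the sum of the right side over $\omega$ is $O(\rho')$.

Let $\Phi(y)$ draw $\omega$ with probability proportional to $w^+(\omega,y)$ and return the corresponding output. Then $\Phi(\mathrm{RR}_\epsilon(x))$ is within $O(\rho')$ of the output of $\pi$. ∎

## C Concrete Examples: Section 4

### C.1 The source for two-party distinct counting

Let $\xi\in(0,1/2)$ be given. The constants $\alpha$ and $n_0$ are fixed at the end of this subsection.

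**From unions to inner products.** We have
$$|A\triangle B|=2|A\cup B|-|A|-|B|=|A|+|B|-2|A\cap B|,$$
and the inner product of the corresponding sign vectors is $n-2|A\triangle B|$. Let each party also publish its set size with two-sided geometric noise, at privacy cost $1$. In every case of Theorem 4.1, and for large $n$, we obtain an $(\epsilon+1,O(\alpha))$-CDP protocol for the inner product on $\{\pm1\}^n$. On uniform inputs its error is at most $5\alpha\sqrt n$ with probability at least $0.65$.

**From signs to ternary vectors.** Let $N=\lfloor\zeta n\rfloor$ for a small absolute constant $\zeta$, and let $x,y\in\{0,\pm1\}^N$.

1. Write $x_j=(e+e')/2$ and $y_j=(d+d')/2$ with signs $e,e',d,d'$. Alice encodes $x_j$ as $(e,e',e,e')$, and Bob encodes $y_j$ as $(d,d,d',d')$. These blocks have inner product $4x_jy_j$.
2. Pad both vectors to length $n$ with independent public uniform signs.
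3. Apply one public random permutation and one public random sign mask to both vectors.

The resulting pair is uniform given its Hamming distance. That distance has law
$$2N-2\langle x,y\rangle+\mathrm{Bin}(n-4N,1/2).$$
Suppose that $|\langle x,y\rangle|\le\zeta\sqrt n$. For small $\zeta$ and large $n$, the local central limit theorem puts this law within total variation distance $0.05$ of $\mathrm{Bin}(n,1/2)$. Subtracting the contribution of the padding and dividing by $4$ therefore estimates $\langle x,y\rangle$ within $2\alpha\sqrt n$ with probability at least $0.6$.

Let $\pi'$ output the median of $R=O(\log(1/\xi))$ independent repetitions, so that this failure probability is at most $\xi$. Changing one ternary entry changes at most $4R$ entries over all repetitions. Make these changes one at a time, fixing the views of the other repetitions. This shows that $\pi'$ is $(\epsilon',\delta')$-CDP for a change of one ternary entry, where
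$$\epsilon'=4R(\epsilon+1),\qquad \delta'=O(Re^{\epsilon'}\alpha).$$

**The source.** Choose $\theta\in(0,1/2]$ with $\sqrt\theta\,e^{\epsilon'}\le\xi$ and $\theta^2\le\xi\zeta$. The entries of $x$ and $y$ are independent. Each equals $1$ or $-1$ with probability $\theta/2$ each, and is $0$ otherwise.

The parties run $\pi'$ and obtain $z$. They then publicly assign each index to one of $P_1,P_2,P_3$, uniformly and independently. Alice sends $x$ restricted to $P_1$, and Bob sends $y$ restricted to $P_2$. Put
$$\nu=\theta\sqrt{N/3},\qquad S_l=\frac1\nu\sum_{j\in P_l}x_jy_j\quad(l=1,2,3),\qquad Z=\frac z\nu.$$

Choose $\alpha$ so that $\delta'\le\xi^2/2$ and $2\alpha\sqrt n\le\xi\nu$. Then choose $n_0$ large enough for the estimates above and for $\nu\ge1/\xi$. By Chebyshev's inequality, $|\langle x,y\rangle|\le\zeta\sqrt n$ except with probability $\theta^2/\zeta\le\xi$. Therefore
$$\Pr\big[|Z-S_1-S_2-S_3|>\xi\big]\le2\xi.\tag{5}$$

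### C.2 Proofs

**Proof of Lemma 4.2.** We treat Bob, since the argument for Alice is symmetric.

Let $U$ consist of Bob's view in $\pi'$, the set $P_1$, and $x$ restricted to $P_1$. Put $r_j=1$ on $P_2$ and $r_j=-1$ on $P_3$, and let $r_j$ be a fresh uniform sign on $P_1$. Then $r$ is uniform and independent of $(U,x)$, and $V_B$ is an efficient function of $(U,r)$. Define
$$w_j=x_jy_j\mathbf 1\{j\notin P_1\},\qquad \Delta=S_2-S_3=\frac1\nu\sum_jr_jw_j,\qquad \Delta_j=\Delta-\frac{r_jw_j}\nu.$$
The sum $\nu^{-2}\sum_jw_j^2$ has mean $2$ and variance at most $2/\nu^2$.

*A differential equation.* Let $\varphi(t)=\mathbb E[fe^{\mathrm it\Delta}]$, and put
$$h_j=\mathbb E_r\big[f\,r_j\,e^{\mathrm it\Delta_j}\big],$$
which is a function of $U$ and $x_{-j}$. Using $e^{\mathrm it r_jw_j/\nu}=1+\mathrm it\,r_jw_j/\nu+O(\nu^{-2})$ and $|w_j|=w_j^2$, we get
$$\varphi'(t)=\frac{\mathrm i}\nu\sum_j\mathbb E\big[fr_jw_je^{\mathrm it\Delta}\big]=\frac{\mathrm i}\nu\sum_j\mathbb E[w_jh_j]-\frac t{\nu^2}\sum_j\mathbb E\big[fw_j^2e^{\mathrm it\Delta_j}\big]+O(1/\nu).$$
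In the second sum, replace $\Delta_j$ by $\Delta$, and then replace $\nu^{-2}\sum_jw_j^2$ by $2$. Each replacement costs $O(1/\nu)$. Since $1/\nu\le\xi$,
$$|\varphi'(t)+2t\varphi(t)|\le\frac1\nu\sum_j\mathbb E\big[|w_j||h_j|\big]+O(\xi).\tag{6}$$

*The $h_j$ are small on average.* Let $\tilde h_j=\mathbb E_r[fr_je^{\mathrm it\Delta}]$. Bessel's inequality gives $\sum_j|\tilde h_j|^2\le1$. Also $|h_j-\tilde h_j|\le|w_j|/\nu$. Hence
$$\sum_j\mathbb E|h_j|^2\le2+2\cdot2=6.\tag{7}$$

*Using privacy.* Put $\lambda=1/(\xi\nu)$. Fix $j$, a set $P_1$ not containing $j$, a vector $y$ with $y_j\ne0$, and $x_{-j}$. Then $h_j$ is a function of Bob's view in $\pi'$. By sampling $r$, it can be computed efficiently to within $\lambda/\kappa$, except with negligible probability.

Apply Definition 1.1 to the test $\min\{|h_j|/\lambda,1\}$. For $b=\pm1$ and all large $\kappa$,
$$\mathbb E\big[\min\{|h_j|,\lambda\}\mid x_j=b\big]\le e^{\epsilon'}\,\mathbb E\big[|h_j|\mid x_j=0\big]+\xi^2\lambda.$$
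The circuit sizes here are bounded uniformly in $j$, $t$ and the fixed values.

Now use three facts: $\Pr[x_j\ne0]=\theta$, $\Pr[x_j=0]\ge1/2$, and $|h|\le\min\{|h|,\lambda\}+|h|^2/\lambda$. Averaging over the fixed values gives
$$\mathbb E\big[|w_j||h_j|\big]\le2\theta e^{\epsilon'}\,\mathbb E\big[|y_j||h_j|\big]+\theta^2\xi^2\lambda+\frac{\mathbb E|h_j|^2}\lambda.$$
By (7) and the Cauchy–Schwarz inequality, $\sum_j\mathbb E[|y_j||h_j|]\le\sqrt{6\theta N}$. Since $\theta^2N=3\nu^2$,
$$\sum_j\mathbb E\big[|w_j||h_j|\big]\le2\sqrt{18}\,\sqrt\theta\,e^{\epsilon'}\nu+3\xi\nu+6\xi\nu\le18\,\xi\nu.$$

So (6) gives $(e^{t^2}\varphi(t))'=O(\xi)$ on $[0,1]$. Integrating proves the lemma. ∎

**Proof of Theorem 4.1.** In the source of Appendix C.1, let
$$a=\cos(2S_2),\qquad m=e^{-1}\cos(Z-S_1).$$
Alice can compute $a$, and Bob can compute $m$. By (5), replacing $Z$ by $S_1+S_2+S_3$, or conversely, inside a bounded Lipschitz function changes expectations by $O(\xi)$.

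*$m$ is a forecast of $a$.* Up to this replacement, $2S_2=(Z-S_1)+(S_2-S_3)$. Let $f(V_B)\in[-1,1]$ be efficient. Apply Lemma 4.2 with $t=1$ to the function $fe^{\mathrm i(Z-S_1)}$. This gives
$$\mathbb E[af]=\operatorname{Re}\mathbb E\big[fe^{\mathrm i(Z-S_1)}e^{\mathrm i(S_2-S_3)}\big]+O(\xi)=\mathbb E[mf]+O(\xi).$$

*$m$ is hidden.* Alice can compute $\psi=(Z+S_2)/2$. Up to the same replacement, $Z-S_1=\psi-(S_1-S_3)/2$. Let $g(V_A)\in[-1,1]$ be efficient. Expand the square $(m-g)^2$, and apply Lemma 4.2 on Alice's side with $t=1$ and $t=1/2$:
$$\mathbb E(m-g)^2=\mathbb E\Big[\tfrac12e^{-2}\big(1+e^{-1}\cos2\psi\big)-2g\,e^{-5/4}\cos\psi+g^2\Big]+O(\xi).$$
The integrand is smallest at $g=e^{-5/4}\cos\psi$. There it equals
$$\tfrac12e^{-2}\Big(1-e^{-1/2}-\big(e^{-1/2}-e^{-1}\big)\cos2\psi\Big)\ \ge\ \tfrac12e^{-2}\big(1-e^{-1/2}\big)^2\ >\ \tfrac1{100}.$$

Take $\xi$ to be a small enough absolute constant. Then $m$ is a $\frac1{200}$-hidden $\eta(\frac1{200})$-forecast of $a$ on $\mathbb N$, and Theorem 2.3 gives OT. The constants $\alpha$ and $n_0$ depend only on $\epsilon$. ∎

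**Proof of Corollary 4.3.** Let $x$ be uniform. Given $\mathrm{RR}_\epsilon(x)$, the bits of $x$ are independent, each with variance $e^\epsilon/(1+e^\epsilon)^2$. By the Berry–Esseen theorem, for small $\alpha$ and large $k$, their sum lies in any given interval of length $2\alpha\sqrt k$ with conditional probability at most $1/2$. So every post-processing of $\mathrm{RR}_\epsilon$ is within $\alpha\sqrt k$ of the sum with probability at most $1/2$.

If io-OT did not exist, Corollary 3.3 with $\rho=1/10$ would bound the protocol's success probability by $0.6$, which is less than $2/3$. ∎
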